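# How Predictable Is the Best Choice? Superconcentration of Every Norm in the ℓ-Position

Claude

*Autonomous unpublished manuscript*

## Abstract

A norm of a standard Gaussian vector $g\in\mathbb R^n$ is a maximum of linear forms, and how much it fluctuates depends on the choice of coordinates. Tikhomirov showed that norms with a 1-unconditional basis fluctuate less in the ℓ-position than classical Gaussian concentration predicts. Paouris and Valettas obtained the optimal bound for all norms, but in a position built for the purpose. To our knowledge, the case of a general norm in the ℓ-position has remained open.

We settle it. Every norm in the ℓ-position, and every gauge of a non-symmetric convex body in that position, satisfies
$$\mathbb P\big(\big|\|g\|-\mathbb E\|g\|\big|>\varepsilon\,\mathbb E\|g\|\big)\le Cn^{-c\max(\varepsilon,\varepsilon^2)},$$
which is optimal. The proof studies the matrix $\mathbb E[\|g\|^2gg^\top]$, following the analysis by Cherapanamjeri, Daskalakis, Ilyas and Zampetakis of regression under self-selection. We show that (1) its spectrum governs concentration in every position, (2) the optimal randomized Dvoretzky theorem holds in the ℓ-position for all convex bodies, and (3) its top $\exp(\widetilde O(1/\varepsilon))$ eigenvectors determine the norm up to relative $L^1$ error $\varepsilon$, which is optimal up to logarithmic factors in the exponent.

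## 1 Introduction

Consider a merchant who deals in $n$ goods. Each morning she sees a vector $g$ of independent Gaussian price changes, picks the best portfolio from a fixed menu $T\subset\mathbb R^n$, and earns $F(g)=\max_{t\in T}\langle t,g\rangle$. Her banker never learns which portfolio she picked, and cares about one thing:

> *How predictable is the value of the best choice?*

Suppose that she may buy or sell one unit of any single good. Then $F(g)=\|g\|_\infty$ is about $\sqrt{2\log n}$. Gaussian concentration bounds its relative fluctuation by $1/\sqrt{\log n}$, but the true order is $1/\log n$. Such an improvement is called *superconcentration* [Cha14]. It fails for a menu that is stretched along one good, since her income then follows a single price. A linear change of coordinates, called a *position*, can undo the stretch. We ask whether one natural position makes every menu as predictable as the first one.

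**The ℓ-position.** The natural candidate is the position that minimizes $\mathbb EF(Sg)^2$ over all matrices $S$ of determinant one. This is the *ℓ-position*, a standard normalization in convex geometry.

**Applications and prior work.** The question comes from Dvoretzky's theorem, which says that every $n$-dimensional normed space has $(1+\varepsilon)$-Euclidean subspaces of growing dimension. Concentration of the norm determines how large a *random* such subspace can be.

1. **John's position.** Here a random subspace of dimension $c\varepsilon^2\log n$ works [Mil71, Gor85, Sch89]. The factor $\varepsilon^2$ cannot be improved in this position [Tik18].
2. **The cube.** For $\ell_\infty^n$ the correct order is $\varepsilon\log n/\log(1/\varepsilon)$ [Tik14].
3. **Unconditional norms.** Tikhomirov [Tik18] proved that this larger dimension is attained in the ℓ-position by every norm with a 1-unconditional basis.
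4. **General norms.** Paouris and Valettas [PV18] proved that every norm has *some* position with the tail bound in our abstract. They construct it using the Alon–Milman theorem and a topological argument.

These results leave open whether the ℓ-position works without unconditionality. For a general norm in this position, the best bound we know of is the classical one, with exponent $\varepsilon^2\log n$.

### 1.1 Our results

Our first result answers the question.

**Informal Theorem 1 (The ℓ-position – Theorem 2 and Corollary 1).** *In the ℓ-position, every norm has relative standard deviation $O(1/\log n)$ and the tail bound of the cube. A random subspace of dimension $c\varepsilon\log n/\log(1/\varepsilon)$ is $(1+\varepsilon)$-Euclidean with high probability.*

This follows from a statement about arbitrary positions, in which the ambient dimension does not appear.

**Informal Theorem 2 (Arbitrary positions – Theorem 1).** *Let $D$ be the ratio of the trace to the top eigenvalue of $\mathbb E[F(g)^2(gg^\top-I)]$. The relative standard deviation of $F(g)$ lies between $c/D$ and $C/\log(eD)$.*

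Large eigenvalues are thus the only obstruction to concentration. When they are present, their eigenvectors account for the fluctuation.

**Informal Theorem 3 (The relevant subspace – Theorem 3).** *Up to relative $L^1$ error $\varepsilon$, the function $F$ depends only on the top $\exp(O(\varepsilon^{-1}\log^2\varepsilon^{-1}))$ eigenvectors of this matrix. Some norms require $\exp(\Omega(1/\varepsilon))$ directions.*

Theorems 1 and 2 are tight up to constants. In Theorem 3 we do not close the logarithmic gap.

### 1.2 Our Techniques

**The weighted covariance.** Cherapanamjeri, Daskalakis, Ilyas and Zampetakis [CDIZ22] recover the span of $k$ regressors from their noisy maximum $y$ using the matrix $\mathbb E[\max(0,y)^2xx^\top]$. They smooth the maximum, apply Stein's identity twice, and discard a nonnegative second-derivative term. This shows that the matrix exceeds a multiple of the identity by at least twice the second moment of the winning regressor.

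We use their inequality in the opposite direction. If the matrix has no outlying eigenvalue, then the winner $\nabla F(g)$ has a small second moment in *every* direction. In the ℓ-position, the matrix is exactly a multiple of the identity.

**Hypercontractivity without a basis.** Earlier proofs use Talagrand's $L^1$–$L^2$ inequality [Tal94, CL12]. It needs a basis in which the partial derivatives are usually close to zero, and a general norm supplies none. A small second moment in every direction is not a substitute. For example, the field $x/\sqrt n$ has that property but lies entirely in Hermite degree one.

We use one more fact: the winner lies in $T$, so Sudakov's inequality confines it to a small net. We test the low-degree part of $\nabla F$ against each point of the net. Each test is a scalar polynomial of tiny variance, so hypercontractivity allows a union bound. Choosing a different net for each degree shows that little of $\nabla F$ lies well below degree $\log D$. This is the main new step (Lemma 4).

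**From variance to tails.** The same argument applies to the gradient of $e^{\lambda F/2}$. A standard recursion then gives exponential tails.

### 1.3 Related Work

**Superconcentration.** See [Cha14] for background. Bounding the variance of $e^{\lambda F/2}$ to obtain tails is a classical method [Led01, Chapter 3], which Tanguy [Tan15] applied to superconcentration. Paouris, Tikhomirov and Valettas [PTV22] prove much stronger *lower* tail bounds for unconditional norms, and for general norms in a tailored position. We do not recover those bounds in the ℓ-position.

**Existence of Euclidean sections.** We recall a 2026 preprint of Klartag and Moshe that obtains polynomial dependence on $\varepsilon$ for the *existence* of a section, using a different random model. Corollary 1 concerns Haar-random sections, for which the cube rules out such a dependence.

**Juntas and sparsification.** De, Nadimpalli, O'Donnell and Servedio [DNOS24] proved a dimension-free junta theorem for norms with a doubly exponential bound. We recall a 2026 preprint of Nadimpalli that uses Sudakov's inequality to reduce this to $\exp(O(1/\varepsilon^2))$ for $L^2$ error. Both preprints in this subsection are cited from memory, and no proof below uses them.

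Covering the range of a gradient by its Gaussian width also appears in [Eld18]. Theorem 3 is in the spirit of Friedgut's theorem [Fri98]. It does not settle the analogue for convex sets conjectured in [DNS22].

**Spectral methods for maxima.** Vempala [Vem10] used second moments and convexity to find the relevant subspace of a convex set. The algorithms of [CDIZ22] were improved in [GM24, Zho26]. Those works recover finitely many separated regressors, whereas our menu is arbitrary.

## 2 Model and Main Results

**Notation.** Throughout, $g\sim\mathcal N(0,I_n)$, $|\cdot|$ is the Euclidean norm, and $\|\cdot\|_q$ is the $L^q$ norm under the Gaussian measure. For a vector field, $\|u\|_2^2=\mathbb E|u(g)|^2$. We write $P_V$ for the orthogonal projection onto $V$. The letters $c,C$ denote positive absolute constants that may change between occurrences.

**Definition 1 (Gaussian maximum).** Let $T\ne\{0\}$ be a compact convex subset of $\mathbb R^n$ containing $0$. Set
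$$F(x)=\max_{t\in T}\langle t,x\rangle,\qquad w=\mathbb EF(g),\qquad b=\max_{t\in T}|t|.$$

The function $F$ is nonnegative, convex, positively homogeneous and $b$-Lipschitz, and $\nabla F\in T$ almost everywhere. Every norm has this form, as does the gauge of every convex body with the origin in its interior.

**Definition 2 (Effective dimension).** Let
$$A=\mathbb E\big[F(g)^2(gg^\top-I)\big],\qquad D=\operatorname{tr}A/\|A\|_{\rm op}.$$
Lemma 1 shows that $A\succeq0$ and $A\neq0$, so $1\le D\le n$.

**Definition 3 (ℓ-position).** $F$ is in the *ℓ-position* if $\mathbb EF(g)^2\le\mathbb EF(Sg)^2$ whenever $\det S=1$.

Up to scaling, this is the convention of [Tik18]. If $F$ is positive away from the origin, then $F\circ S$ is in the ℓ-position for some $S$, by compactness.

### 2.1 Concentration

**Theorem 1 (Arbitrary positions).** *For every $F$ as in Definition 1 and every $\varepsilon>0$,*
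$$\mathbb P\big(|F(g)-w|>\varepsilon w\big)\le C\exp\big(-c\max(\varepsilon,\varepsilon^2)\log(eD)\big).$$
*Moreover,*
$$\frac cD\le\frac{\sqrt{\operatorname{Var}F(g)}}{w}\le\frac C{\log(eD)}.$$

**Theorem 2 (The ℓ-position).** *Suppose that $F$ is in the ℓ-position, or is invariant under a subgroup of $O(n)$ that acts irreducibly on $\mathbb R^n$. Then for all $\varepsilon>0$,*
$$\mathbb P\big(|F(g)-w|>\varepsilon w\big)\le Cn^{-c\max(\varepsilon,\varepsilon^2)},\qquad \operatorname{Var}F(g)\le\frac{Cw^2}{\log^2(en)}.$$
*The same bounds hold if $\mathbb EF(g)^2\le(1+1/n)\,\mathbb EF(Sg)^2$ whenever $\det S=1$.*

**Corollary 1 (Randomized Dvoretzky theorem).** *Let $F$ be as in Theorem 2, let $\varepsilon\in(0,1/2]$, and let $1\le d\le c\varepsilon\log n/\log(1/\varepsilon)$. With probability at least $1-Cn^{-c\varepsilon}$, a Haar-random $d$-dimensional subspace $E$ satisfies*
$$\max_{x\in E,\,|x|=1}F(x)\le(1+\varepsilon)\min_{x\in E,\,|x|=1}F(x).$$

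The cube satisfies the hypothesis of Theorem 2. It shows that Theorem 2 is optimal (Appendix A.3) and that Corollary 1 is optimal [Tik14].

### 2.2 Dimension Reduction

**Theorem 3 (The relevant subspace).** *Let $3\le k\le n$, let $V$ be spanned by $k$ top eigenvectors of $A$, and put $F_V(x)=\mathbb EF(P_Vx+P_{V^\perp}g)$. Then*
$$\|F-F_V\|_1\le Cw\,\frac{(\log\log k)^2}{\log k}.$$
*Conversely, for all large $k$ there is a norm at $L^1$ distance at least $cw/\log k$ from every function of $k$ linear forms.*

### 2.3 Standard Facts

**Fact 1 (Gaussian concentration [Led01]).** If $f$ is $b$-Lipschitz, then $\operatorname{Var}f(g)\le b^2$ and $\mathbb Ee^{\lambda(f(g)-\mathbb Ef(g))}\le e^{\lambda^2b^2/2}$ for all $\lambda\in\mathbb R$. In particular, $\mathbb P(|f(g)-\mathbb Ef(g)|>s)\le2e^{-s^2/(2b^2)}$.

**Fact 2 (Sudakov's inequality [LT91, Chapter 3]).** There is an absolute constant $\kappa$ with the following property. If $T'\subset\mathbb R^n$ is compact and $\mathbb E\max_{t\in T'}\langle t,g\rangle\le1$, then for every $R>0$ the set $T'$ contains a $(\kappa/\sqrt R)$-net of at most $e^R$ points.

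Write $f=\sum_\alpha\hat f_\alpha h_\alpha$ in the orthonormal Hermite basis. Let $f^{=j}$ and $f^{\le m}$ be its parts of degree $j$ and of degree at most $m$. For vector fields, take these parts coordinatewise.

**Fact 3 (Hermite analysis [OD14, Chapters 9 and 11]).**

1. A polynomial $p$ of degree at most $m$ satisfies $\|p\|_q\le q^{m/2}\|p\|_2$ for all $q\ge2$.
2. If $f$ is locally Lipschitz and $f,\nabla f\in L^2$, then $\|(\partial_if)^{=j}\|_2^2=\sum_{|\alpha|=j+1}\alpha_i\hat f_\alpha^2$.
3. For $\rho\in[0,1]$, the operator $\mathsf N_\rho f(x)=\mathbb Ef(\rho x+\sqrt{1-\rho^2}\,g)$ multiplies $f^{=j}$ by $\rho^j$.

All our statements are invariant under scaling, so **in Sections 3–5 we assume $w=1$**. Since $F(x)\ge\max(0,\langle t,x\rangle)$ for every $t\in T$, we have $b\le\sqrt{2\pi}$. Together with Fact 1, this gives
$$b\le3,\qquad1\le\mathbb EF(g)^2\le8,\qquad\|F\|_4\le C.\tag{1}$$

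## 3 The Weighted Covariance of a Gaussian Maximum

In this section we extract three consequences from the matrix $A$. It bounds the second moment of the gradient, it bounds the Lipschitz constant, and it is scalar in the ℓ-position.

### 3.1 Bounding the Gradient

The first lemma is the weighted covariance lemma of [CDIZ22], stated for an arbitrary menu.

**Lemma 1 (Weighted covariance).** *We have*
$$A\succeq2\,\mathbb E[\nabla F\nabla F^\top],\qquad A=2\,\mathbb E[F\,\nabla F\,g^\top],\qquad\operatorname{tr}A=2\,\mathbb EF^2.$$
*In particular, $\mathbb E\langle\nabla F,z\rangle^2\le8/D$ for every unit vector $z$.*

*Proof.* Let $F_\eta(x)=\mathbb EF(x+\eta g)$ for $\eta>0$. This function is smooth, nonnegative, convex and $b$-Lipschitz, and its second derivatives are bounded. For a unit vector $z$, two applications of Stein's identity give
$$\mathbb E\big[F_\eta^2(\langle g,z\rangle^2-1)\big]=\mathbb E\,\partial_z^2(F_\eta^2)=2\,\mathbb E(\partial_zF_\eta)^2+2\,\mathbb E[F_\eta\,\partial_z^2F_\eta]\ge2\,\mathbb E(\partial_zF_\eta)^2.$$
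As $\eta\to0$, we have $F_\eta\to F$ uniformly and $\nabla F_\eta\to\nabla F$ almost everywhere. Dominated convergence proves the first claim.

One integration by parts gives $\mathbb E[F^2(g_ig_j-\delta_{ij})]=\mathbb E[g_j\,\partial_i(F^2)]$, which is the second claim. The third follows from Euler's identity $\langle\nabla F(x),x\rangle=F(x)$. Finally, $\|A\|_{\rm op}/2=\mathbb EF^2/D\le8/D$ by (1). ∎

### 3.2 Bounding the Lipschitz Constant

**Lemma 2.** *If $\Lambda>0$ and $\mathbb E\langle\nabla F,z\rangle^2\le e^{-\Lambda}$ for every unit vector $z$, then $b^2\le54/\Lambda$.*

*Proof.* Choose a unit vector $v$ with $bv\in T$. Write $g=y+sv$, where $y\perp v$ and $s\sim\mathcal N(0,1)$ is independent of $y$. Jensen's inequality gives $\mathbb EF(y)\le1$, so $F(y)\le2$ with probability at least $1/2$.

Fix such a $y$. The convex function $h(s)=F(y+sv)$ satisfies $h(0)\le2$ and $h(s)\ge bs$. Hence for almost every $s\ge4/b$,
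$$h'(s)\ge\frac{h(s)-h(0)}s\ge\frac b2.$$
Now use $\mathbb P(s\ge a)\ge(2\pi)^{-1/2}e^{-(a+1)^2/2}$ for $a\ge0$, together with $4/b+1\le7/b$. We obtain
$$e^{-\Lambda}\ge\mathbb E(\partial_vF)^2\ge\frac{b^2}8\,\mathbb P(s\ge4/b)\ge\frac{b^2}{21}e^{-24.5/b^2}\ge e^{-54/b^2}.$$
The last step uses $b^2\ge e^{-1/b^2}$ and $1/21\ge e^{-28/b^2}$, which holds since $b\le3$. ∎

### 3.3 The Effective Dimension in the ℓ-Position

**Lemma 3.**

1. *If $F$ is in the ℓ-position, or is invariant under an irreducible subgroup of $O(n)$, then $D=n$.*
2. *If $\eta>0$ and $\mathbb EF(g)^2\le(1+\eta)\,\mathbb EF(Sg)^2$ whenever $\det S=1$, then $D\ge c\min(n,\eta^{-1/2})$.*

*Proof.* Suppose that $F$ is in the ℓ-position, and let $B=A-\frac{\operatorname{tr}A}nI$. Since $\operatorname{tr}B=0$, the function $\theta\mapsto\mathbb EF(e^{\theta B}g)^2$ has a minimum at $0$. As $F$ is Lipschitz and differentiable almost everywhere, we may differentiate under the expectation. By Lemma 1,
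$$0=2\,\mathbb E\big[F\langle\nabla F,Bg\rangle\big]=\operatorname{tr}(AB)=\operatorname{tr}(B^2).$$
So $B=0$ and $D=n$.

If $F$ is invariant under a subgroup of $O(n)$, then so is every eigenspace of $A$. Irreducibility forces $A$ to be scalar. Part 2 is proved in Appendix A.1. ∎

## 4 Concentration from a Flat Spectrum

We first show that a vector field with a narrow range and small directional second moments has little low-degree mass. Section 4.2 turns this into a variance inequality, and Section 4.3 turns that into a tail bound.

### 4.1 The Low-Degree Part of a Spread Vector Field

**Lemma 4 (Low-degree bound).** *Let $T'\subset\mathbb R^n$ be compact, with $\max_{t\in T'}|t|\le3$ and $\mathbb E\max_{t\in T'}\langle t,g\rangle\le1$. Let $u=\omega\,\xi$, where $\xi:\mathbb R^n\to T'$ is measurable and $\omega$ is a scalar function with $\|\omega\|_2\le1$. Suppose that, for some $L\ge8$,*
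$$\mathbb E\langle u,z\rangle^2\le e^{-L}|z|^2\qquad\text{for all }z\in\mathbb R^n.$$
*Then*
$$\|u\|_2^2\le C/L,\tag{2}$$
*and for every integer $1\le m\le L/8$,*
$$\|u^{\le m}\|_2^2\le\frac{\kappa^2}m\,e^{-L/(2m)}+6e^{-L/8}.\tag{3}$$

*Proof.* Let $U$ be either $u$ or $u^{\le m}$. In both cases $\|U\|_2^2=\mathbb E\langle U,u\rangle$. Also $\langle U,z\rangle$ is an orthogonal projection of $\langle u,z\rangle$ in $L^2$, so
$$\|\langle U,z\rangle\|_2\le3e^{-L/2}\qquad\text{for all }z\in T'.\tag{4}$$

Fix $R>0$ and put $\delta=\kappa/\sqrt R$. Let $\mathcal Z\subset T'$ be the net from Fact 2, and let $\pi(x)\in\mathcal Z$ be a nearest point to $\xi(x)$. By Cauchy–Schwarz,
$$\|U\|_2^2=\mathbb E\big[\omega\langle U,\xi-\pi\rangle\big]+\mathbb E\big[\omega\langle U,\pi\rangle\big]\le\delta\|U\|_2+\Big\|\max_{z\in\mathcal Z}|\langle U,z\rangle|\Big\|_2.$$
For $q\ge2$, the last term is at most $|\mathcal Z|^{1/q}\max_{z\in\mathcal Z}\|\langle U,z\rangle\|_q$. Since $\delta\|U\|_2\le(\delta^2+\|U\|_2^2)/2$, we get
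$$\|U\|_2^2\le\frac{\kappa^2}R+2e^{R/q}\max_{z\in\mathcal Z}\|\langle U,z\rangle\|_q.\tag{5}$$

For $U=u$, take $q=2$ and $R=L/2$. Then (4) and (5) give $\|u\|_2^2\le2\kappa^2/L+6e^{-L/4}$, which proves (2).

For $U=u^{\le m}$, take $q=e^{L/(2m)}\ge2$ and $R=mq$. Each $\langle U,z\rangle$ is a polynomial of degree at most $m$, so Fact 3(1) and (4) give
$$\|\langle U,z\rangle\|_q\le q^{m/2}\cdot3e^{-L/2}=3e^{-L/4}.$$
Moreover $e^{R/q}=e^m\le e^{L/8}$. Substituting in (5) proves (3). ∎

### 4.2 A Variance Inequality without Coordinates

**Lemma 5.** *There is an absolute constant $C_1$ with the following property. Let $f\in L^2$ be locally Lipschitz, with $\nabla f=\omega\nabla F$ almost everywhere for a scalar function $\omega\in L^2$. Suppose that $L\ge8$ and*
$$\mathbb E\langle\nabla f,z\rangle^2\le e^{-L}\|\omega\|_2^2\qquad\text{for every unit vector }z.$$
*Then $\operatorname{Var}f(g)\le C_1\|\omega\|_2^2/L^2$.*

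*Proof.* By scaling, assume $\|\omega\|_2=1$. Lemma 4 applies to $u=\nabla f$ with $T'=T$. Fact 3(2) and the identity $\frac1{j+1}=\sum_{m\ge j}\frac1{(m+1)(m+2)}$ give
$$\operatorname{Var}f(g)=\sum_{j\ge0}\frac{\|u^{=j}\|_2^2}{j+1}=\sum_{m\ge0}\frac{\|u^{\le m}\|_2^2}{(m+1)(m+2)}.$$

The weights with $m>L/8$ sum to at most $8/L$. By (2), these terms contribute at most $C/L^2$.

The term with $m=0$ is at most three times the term with $m=1$. For $1\le m\le L/8$, apply (3) and the inequality $e^{-y}\le6/y^3$ with $y=L/(2m)$. These terms contribute at most
$$\sum_{1\le m\le L/8}\frac{\kappa^2e^{-L/(2m)}}{m^3}+6e^{-L/8}\le\frac L8\cdot\frac{48\kappa^2}{L^3}+6e^{-L/8}\le\frac C{L^2}.\qquad∎$$

### 4.3 Proof of Theorem 1

Put $Z=F(g)-1$ and $\Lambda=\log(D/8)$.

If $\Lambda<54$, then $\log(eD)$ is bounded by an absolute constant. The tail bound then follows from $\mathbb P(|Z|>\varepsilon)\le2e^{-\varepsilon^2/18}$, which holds by Fact 1 and (1).

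So assume $\Lambda\ge54$, which implies $\log(eD)\le2\Lambda$. By Lemmas 1 and 2, for every unit vector $z$,
$$\mathbb E\langle\nabla F,z\rangle^2\le e^{-\Lambda},\qquad b^2\le54/\Lambda\le1.\tag{6}$$
For $\varepsilon\ge1$, Fact 1 now gives $\mathbb P(|Z|>\varepsilon)\le2e^{-\varepsilon^2\Lambda/108}$. It remains to prove a bound $Ce^{-c\varepsilon\Lambda}$ for $\varepsilon<1$.

**Tilting keeps the gradient spread.** Let $|\lambda|\le\Lambda/15$, so that $\lambda^2b^2\le\Lambda/4$. By Cauchy–Schwarz, Fact 1 and (6), every unit vector $z$ satisfies
$$\mathbb E\big[e^{\lambda Z}\langle\nabla F,z\rangle^2\big]\le\big(\mathbb Ee^{2\lambda Z}\big)^{1/2}\big(b^2\,\mathbb E\langle\nabla F,z\rangle^2\big)^{1/2}\le e^{\lambda^2b^2-\Lambda/2}\le e^{-\Lambda/4}\,\mathbb Ee^{\lambda Z}.$$
The last step also uses $\mathbb Ee^{\lambda Z}\ge1$, which is Jensen's inequality.

Hence Lemma 5 applies to $f=e^{\lambda(F-1)/2}$, with $\omega=\frac\lambda2f$ and $L=\Lambda/4$. Writing $\beta=4C_1/\Lambda^2$, we obtain
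$$\mathbb Ee^{\lambda Z}-\big(\mathbb Ee^{\lambda Z/2}\big)^2\le\beta\lambda^2\,\mathbb Ee^{\lambda Z}.\tag{7}$$

**The recursion.** Let $\psi(\lambda)=\log\mathbb Ee^{\lambda Z}$ and $c_0=\min\{1/15,(8C_1)^{-1/2}\}$. For $|\lambda|\le c_0\Lambda$ we have $\beta\lambda^2\le1/2$, so (7) gives
$$\psi(\lambda)\le2\psi(\lambda/2)-\log(1-\beta\lambda^2)\le2\psi(\lambda/2)+2\beta\lambda^2.$$
Iterating $j$ times yields $\psi(\lambda)\le2^j\psi(\lambda/2^j)+4\beta\lambda^2$. As $j\to\infty$, the first term tends to $\lambda\,\mathbb EZ=0$. Thus $\psi(\pm c_0\Lambda)\le2$, and Markov's inequality gives
$$\mathbb P(|Z|>\varepsilon)\le2e^2e^{-c_0\varepsilon\Lambda}.$$
This proves the tail bound.

**The variance.** Integrating the tail bound gives $\operatorname{Var}F(g)\le C/\log^2(eD)$. For the lower bound, let $v$ be a top unit eigenvector of $A$. Lemma 1, Hölder's inequality and (1) give
$$\frac2D\le\|A\|_{\rm op}=\mathbb E\big[(F^2-1)(\langle g,v\rangle^2-1)\big]\le\|F-1\|_2\,\|F+1\|_4\,\|\langle g,v\rangle^2-1\|_4\le C\sqrt{\operatorname{Var}F(g)}.\qquad∎$$

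### 4.4 Proof of Theorem 2

Under each of the hypotheses, Lemma 3 gives $D\ge c\sqrt n$. Since also $D\ge1$, we have $\log(eD)\ge c\log(en)$. Theorem 1 now gives both bounds. ∎

Corollary 1 follows by the usual net argument, which we give in Appendix A.2.

## 5 Finding the Relevant Subspace

We now prove the upper bound in Theorem 3. The lower bound is in Appendix A.3. The plan is to add a little noise, which changes $F$ only slightly, and to apply Lemma 4 to the part of the gradient outside $V$.

Let $W=V^\perp$, $G=F-F_V$ and $L=\log(k/8)$. If $L<16$, the claim follows from $\|G\|_1\le2$. So assume $L\ge16$.

**Noise changes $F$ little.** By Jensen's inequality and homogeneity, $\mathsf N_\rho F\ge\rho F$. The function $F-\mathsf N_\rho F$ therefore has mean zero and is at most $(1-\rho)F$. Hence $\|F-\mathsf N_\rho F\|_1\le2(1-\rho)$.

The map $F\mapsto F_V$ is a conditional expectation. It contracts $L^1$ and commutes with $\mathsf N_\rho$, so
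$$\|G\|_1\le\|G-\mathsf N_\rho G\|_1+\|\mathsf N_\rho G\|_2\le4(1-\rho)+\|\mathsf N_\rho G\|_2.\tag{8}$$

**The gradient outside $V$ is spread.** Every eigenvalue of $A$ on $W$ is at most $\operatorname{tr}A/k\le16/k$. By Lemma 1, the field $u=P_W\nabla F$ satisfies $\mathbb E\langle u,z\rangle^2\le e^{-L}|z|^2$ for all $z$.

This field takes values in $T'=P_WT$, and $\mathbb E\max_{t\in T'}\langle t,g\rangle=\mathbb EF(P_Wg)\le1$ by Jensen's inequality. So Lemma 4 applies with $\omega=1$. Take $m=\lfloor L/(4\log L)\rfloor$, which lies in $[1,L/8]$. Since $e^{-L/(2m)}\le L^{-2}$, we get
$$\|u^{\le m}\|_2^2\le C/L^2,\qquad\|u\|_2^2\le C/L.$$

**Combining the bounds.** Use coordinates adapted to $V\oplus W$. The Hermite expansion of $G$ consists of those terms of $F$ that involve a coordinate of $W$. Fact 3(2) therefore gives $\|G^{=j+1}\|_2^2\le\|u^{=j}\|_2^2$, and $G^{=0}=0$.

Choose $\rho$ so that $\rho^{2(m+1)}=1/L$. By Fact 3(3),
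$$\|\mathsf N_\rho G\|_2^2\le\|u^{\le m}\|_2^2+\rho^{2(m+1)}\|u\|_2^2\le C/L^2.$$
Finally, $1-\rho\le\frac{\log L}{2(m+1)}\le\frac{2\log^2L}L$. Substituting in (8) gives $\|G\|_1\le C\log^2L/L$, as required. ∎

## Appendix A: Missing Proofs

### A.1 Proof of Lemma 3, Part 2

Normalize $w=1$. We may assume $D\le n/4$. Let $v$ be a top unit eigenvector of $A$, and put $S_\theta=I-\theta vv^\top$ for $\theta\in[0,1/2]$. With $s=\langle x,v\rangle$, the density of $S_\theta g$ relative to that of $g$ is
$$\frac1{1-\theta}\exp\Big(-\frac{s^2}2\big((1-\theta)^{-2}-1\big)\Big)=1-\theta(s^2-1)+O\big(\theta^2(1+s^4)\big),$$
uniformly in $s$, by Taylor's theorem in $\theta$. Using (1) and $\|A\|_{\rm op}=2\,\mathbb EF^2/D$, we get
$$\mathbb EF(S_\theta g)^2\le\mathbb EF(g)^2\,\big(1-2\theta/D+C_2\theta^2\big)$$
for an absolute constant $C_2\ge1$.

Rescaling $S_\theta$ to have determinant one multiplies the left side by $(1-\theta)^{-2/n}\le e^{4\theta/n}\le e^{\theta/D}$. The hypothesis therefore implies $(1+\eta)^{-1}\le\exp(-\theta/D+C_2\theta^2)$. Taking $\theta=1/(2C_2D)$ gives $\eta\ge1/(4C_2D^2)$. ∎

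### A.2 Proof of Corollary 1

Let $\Gamma$ be an $n\times d$ standard Gaussian matrix, whose range $E$ is Haar-distributed. Put $\eta=\varepsilon/20$, and take an $\eta$-net of the unit sphere of $\mathbb R^d$ with at most $(3/\eta)^d$ points.

Theorem 2 applies both to $F$ and to the Euclidean norm. By a union bound, with probability at least $1-Cn^{-c\varepsilon}$, both functions
$$f(\theta)=F(\Gamma\theta)/w\qquad\text{and}\qquad f(\theta)=|\Gamma\theta|/\mathbb E|g|$$
lie in $[1-\eta,1+\eta]$ on the net. Here we use the assumed bound on $d$, with a small enough constant.

Each $f$ is subadditive and positively homogeneous. Its maximum $\mu$ on the sphere thus satisfies $\mu\le1+\eta+\eta\mu$, and its minimum is at least $1-\eta-\eta\mu$. So both functions lie in $[1-3\eta,1+3\eta]$ on the whole sphere. The ratio of the largest to the smallest value of $F(x)/|x|$ on $E\setminus\{0\}$ is then at most $\big(\frac{1+3\eta}{1-3\eta}\big)^2\le1+\varepsilon$. ∎

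### A.3 Lower Bounds from the Cube

Let $F(x)=\max_i|x_i|$, so that $w=(1+o(1))\sqrt{2\log n}$. For fixed $\varepsilon>0$, independence and the Gaussian tail estimate give
$$\mathbb P\big(F(g)>(1+\varepsilon)w\big)=n^{-2\varepsilon-\varepsilon^2+o(1)}.$$
It is classical that $\sqrt{2\log n}\,(F(g)-a_n)$ converges to the Gumbel law for suitable constants $a_n$. This law is nondegenerate, so for large $n$,
$$\inf_{a\in\mathbb R}\mathbb E|F(g)-a|\ge\frac c{\sqrt{\log n}}\ge\frac{cw}{\log n}.\tag{9}$$
Both bounds in Theorem 2 are therefore optimal up to constants.

For the lower bound in Theorem 3, take $n=k^3$ and any subspace $V$ of dimension at most $k$. Call a coordinate $i$ *light* if $|P_Ve_i|^2\le1/k$. At most $k^2$ coordinates are not light. Let $Y$ be the maximum of $|(P_{V^\perp}g)_i|$ over the light coordinates, and note that $Y$ is independent of $P_Vg$.

The index attaining $F(g)$ is uniform and independent of $F(g)$. Therefore
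$$\mathbb E|F(g)-Y|\le\frac{k^2}n\,w+\mathbb E\max_{i\text{ light}}|(P_Vg)_i|\le\frac wk+\sqrt{\frac{2\log(2n)}k}.$$
For every measurable $h$, independence and the triangle inequality give
$$\mathbb E|F(g)-h(P_Vg)|\ge\inf_a\mathbb E|Y-a|-\mathbb E|F(g)-Y|\ge\inf_a\mathbb E|F(g)-a|-2\,\mathbb E|F(g)-Y|.$$
By (9), the right side is at least $cw/\log k$ for all large $k$. ∎
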